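\documentclass[smallextended]{svjour3}
\usepackage{amsmath,amssymb,algorithm}
\usepackage[noend]{algorithmic}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bic}{\boldsymbol{c}}
\newcommand{\bix}{\boldsymbol{x}}
\newcommand{\biy}{\boldsymbol{y}}
\newcommand{\bichi}{\boldsymbol{\chi}}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ex}{\mathrm{ex}}

\title{Maximizing Submodular Functions over the Integer Lattice in Random Order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subtitle{The optimal ratio for the submodular secretary problem with large capacities}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
In the submodular secretary problem, elements arrive in random order, each must be accepted or rejected on arrival, and the goal is to maximize a submodular function of the accepted set. For a monotone function and a cardinality bound $r\to\infty$, the best known competitive ratio was $1/e$, and it required exponential time.

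We show that the optimal ratio tends to exactly $1-1/e$. A polynomial-time algorithm achieves $1-1/e-O(\sqrt{(\log r)/r})$, and no online algorithm exceeds $1-(1-1/r)^r$, whatever its running time. The algorithm applies to diminishing return submodular functions over the integer lattice, and to any intersection of polymatroid and knapsack constraints with logarithmically large capacities. A variant achieves $1/e-o(1)$ for non-monotone functions. In contrast with the offline setting, no positive ratio is possible without the diminishing return property.
\end{abstract}

\section{Introduction}\label{sec:intro}

Many allocation problems ask how many units of each type of good to buy. Their objectives are functions on the integer lattice $\bbZ_+^E$, and they typically have diminishing returns. Such functions are called \emph{DR-submodular}. Soma and Yoshida~\cite{SY} showed that a monotone DR-submodular function can be maximized within a factor $1-1/e-\epsilon$ in polynomial time under a cardinality, a polymatroid, or a knapsack constraint. The factor $1-1/e$ cannot be improved with polynomially many queries~\cite{NW}.

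These algorithms see the whole supply and scan it repeatedly. In applications such as advertising, the units are offered one at a time, and a declined unit does not come back. When the order of the offers is random, this is the \emph{submodular secretary problem}, introduced for set functions by Bateni, Hajiaghayi, and Zadimoghaddam~\cite{BHZ} and by Gupta et al.~\cite{GRST}.

For linear objectives, deciding online costs almost nothing once the capacities are large. Kleinberg~\cite{Kleinberg} obtained the ratio $1-O(1/\sqrt r)$ for selecting $r$ elements, and similar bounds hold for packing programs~\cite{AD,KRTV}. It is natural to ask whether the same is true of submodular objectives, that is, whether the offline factor $1-1/e$ can be attained online. The best bound known to us is due to Kesselheim and T\"onnis~\cite{KT}. Their ratio tends to $\alpha/e$, where $\alpha$ is the factor of an offline subroutine, so it is at most $1/e$ even with unlimited computation. The factor $1-1/e-\epsilon$ has been reached only in models that allow decisions to be postponed~\cite{ASS,LRVZ}.

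\subsection{Main Results}
We answer this question affirmatively, and we show that $1-1/e$ is the exact limit. Unless stated otherwise, $f$ is non-negative, monotone, and DR-submodular. Set functions are a special case. All our algorithms run in polynomial time.

\begin{description}
\item[Cardinality Constraint:] For the constraint $\bix(E)\le r$, we obtain the competitive ratio $1-1/e-O(\sqrt{(\log r)/r})$. The algorithm makes at most two value queries per arrival and stores no unit that it has rejected.

\item[Polymatroid Constraint:] For the constraint $\bix\in kP$, where $P$ is an arbitrary integral polymatroid and $r$ is the rank of $kP$, we obtain $1-1/e-O(\sqrt{(\log r)/k})$. This includes $k$-fold unions of arbitrary matroids.

\item[Knapsack Constraints:] For $d$ knapsack constraints in which every unit uses at most a $1/k$ fraction of each budget, we obtain $1-1/e-O(\sqrt{\log(dk)/k})$.

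\item[Hardness:] Under the constraint $\bix(E)\le r$, no online algorithm has a ratio greater than $1-(1-1/r)^r$. No restriction is placed on time, memory, or queries. If $f$ is monotone but only lattice submodular, then no positive ratio is possible for any $r\ge2$, although the offline factor is still $1-1/e-\epsilon$~\cite{SY}.

\item[Non-monotone Functions:] Without monotonicity, the first three results hold with $1/e$ in place of $1-1/e$.
\end{description}

The first three results are cases of Theorem~\ref{thm:main}, which allows any intersection of such constraints. The hardness results are Theorems~\ref{thm:hard} and~\ref{thm:lattice}, and the non-monotone result is Theorem~\ref{thm:nonmono}.

We do not determine the optimal ratio for small capacities or for non-monotone functions. Our model also does not cover arrivals that offer several mutually exclusive options, as in online submodular welfare.

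\subsection{Technical Contribution}
The threshold greedy method~\cite{BV,SY} makes one pass for each threshold. We have only one pass, and the right threshold depends on the instance and on the units already accepted. Our algorithm accepts a unit at time $t\in[0,1]$ if $e^t$ times its marginal value exceeds a price. The price rises with every acceptance and decays with time.

\begin{description}
\item[Rejected Units Leave No Trace:] The difficulty with random order is that the optimal units still to come may be exactly those that the current solution has made useless. After a short sampling phase, our algorithm changes its state only when it accepts a unit. Hence, if an optimal unit has not been accepted, the run is identical to the run from which that unit is absent. This lets us analyze the unit as if it were offered at rate one at all times, even after it has in fact been rejected. The observation is closely related to the conditioning arguments of Agrawal, Shadravan, and Stein~\cite{ASS} and Liu et al.~\cite{LRVZ}. Their algorithms compare several candidates before choosing one. We combine the observation with prices, so that every decision is immediate.

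\item[Prices for Polymatroids:] Exponential prices are standard in online packing~\cite{AAP,AD}. A polymatroid has exponentially many inequalities, so we do not price them separately. Instead, we charge for the excess of the solution over a ladder of scaled copies of the polymatroid, and the ladder moves upward with time. The construction is related to principal partitions~\cite{Fujishige} and to the water levels of Hathcock et al.~\cite{HJPSZ}. We prove that the decay of the resulting potential pays for the prices of any feasible solution. The weight $e^t$ comes from the analysis of continuous greedy~\cite{CCPV} and its distorted variant~\cite{Feldman}.

\item[Hiding the Supply:] Our hard objective is a product function of the kind used in value-oracle lower bounds~\cite{MSV}, but we reveal it to the algorithm. Only the supply is hidden. Under our supply distribution, every arriving unit is almost surely the last one of its type, although some type has $r$ units.
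\end{description}

\subsection{Related Work}
For monotone functions and a cardinality constraint, the ratio $(1-1/e)/7$ of~\cite{BHZ} was improved to about $0.170$ by Feldman, Naor, and Schwartz~\cite{FNSsec}, and then by Kesselheim and T\"onnis~\cite{KT}, who also treat packing constraints. Constant ratios for non-monotone functions appear in~\cite{BHZ,GRST}. Feldman and Zenklusen~\cite{FZ} reduce submodular matroid secretary problems to linear ones at a loss in the ratio. Linear objectives over $k$-fold matroid unions are studied in~\cite{GHKQ}.

Random-order streaming algorithms may keep candidates and choose among them at the end. Norouzi-Fard et al.~\cite{NF} exceeded $1/2$ in this model. Agrawal et al.~\cite{ASS} reached $1-1/e-\epsilon$ with a shortlist and proved an upper bound of $7/8$ for shortlists of sublinear size. Liu et al.~\cite{LRVZ} reduced the memory to $O(r/\epsilon)$, obtained $1/e-\epsilon$ for non-monotone functions, and proved that $1-1/e$ is optimal with sublinear memory. Their hardness result does not apply to secretary algorithms, which may remember every rejected element. Further constraints are treated in~\cite{BFLS}.

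Online submodular welfare has been studied with i.i.d.\ arrivals~\cite{KPV} and in random order~\cite{KMZ}. Offline, Ene and Nguyen~\cite{EN} reduced DR-submodular maximization to the set case, and Terao~\cite{Terao} recently obtained $1-1/e-\epsilon$ for a matroid with a nearly linear number of queries.

\subsection{Organization of This Paper}
Section~\ref{sec:pre} defines the constraints and the online model. Section~\ref{sec:alg} presents and analyzes the algorithms. Section~\ref{sec:hard} proves the hardness results.

\section{Preliminaries}\label{sec:pre}

\paragraph{Notation}
The ground set of types is $E$, and $\bichi_a$ is the unit vector of $a\in E$. We write $\bix(A)=\sum_{a\in A}\bix(a)$, and we extend other numerical weights to sets by summation in the same way. For a set function $f$, we write $S+u=S\cup\{u\}$ and $f(u\mid S)=f(S+u)-f(S)$.

\subsection{Submodularity and the Diminishing Return Property}
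A function $f:\bbZ_+^E\to\bbR_+$ is \emph{DR-submodular} if
\[
f(\bix+\bichi_a)-f(\bix)\ge f(\biy+\bichi_a)-f(\biy)\qquad(\bix\le\biy,\ a\in E).
\]
It is \emph{lattice submodular} if it satisfies the weaker condition $f(\bix)+f(\biy)\ge f(\bix\vee\biy)+f(\bix\wedge\biy)$. We assume throughout that $f(\mathbf 0)=0$.

A supply $\bic\in\bbZ_+^E$ defines a set $U$ of $N=\bic(E)$ \emph{units}, of which $\bic(a)$ have type $a$. For $S\subseteq U$, we let $f(S)$ be the value of the vector counting the types in $S$. If $f$ is DR-submodular, this is a submodular set function on $U$. Being non-negative, it is also subadditive.

Fix an order on a set $T$, and let $\pi(u)$ be the marginal value of $u$ with respect to its predecessors in $T$. Submodularity gives
\begin{equation}\label{eq:additive}
\pi(T)=f(T),\qquad \pi(T')\le f(T')\quad(T'\subseteq T).
\end{equation}
We use two known results.

\begin{lemma}[{\cite{Sviridenko} for monotone functions, \cite{GRST} with~\cite{BFNS15} in general}]\label{lem:offline}
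For an absolute constant $c_0$, there is a deterministic polynomial-time algorithm that maximizes a non-negative submodular set function under one knapsack constraint within a factor $1/c_0$.
\end{lemma}

\begin{lemma}[{\cite[Lemma 2.2]{BFNS14}}]\label{lem:sampling}
Let $g$ be a non-negative submodular set function. If a random set $S$ contains each element with probability at most $p$, not necessarily independently, then $\E[g(S)]\ge(1-p)g(\emptyset)$.
\end{lemma}

\subsection{Polymatroid and Knapsack Constraints}\label{subsec:constraints}
We describe all constraints in one form. There are a \emph{capacity} $k\ge1$ and $d$ pairs $(w_i,\rho_i)$. Here $w_i:E\to[0,1]$ is a weight function, and $\rho_i:2^E\to\bbZ_+$ is monotone and submodular, with $\rho_i(\emptyset)=0$ and $\rho_i(\{a\})\ge1$ for all $a\in E$. A unit has the weights of its type, and a set of units has the ranks of its set of types. A set $S\subseteq U$ is \emph{feasible} if
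\begin{equation}\label{eq:feasible}
w_i(T)\le k\rho_i(T)\qquad\text{for all }T\subseteq S\text{ and all }i.
\end{equation}
Let $R$ be any number with
\[
R\ge\max\Bigl\{3,\ k\sum_{i=1}^d\rho_i(E)\Bigr\}.
\]

If $w_i\equiv1$, constraint $i$ says that $\bix\in kP$, where $P$ is the polymatroid with rank function $\rho_i$. (Types of rank zero are unusable and can be ignored.) If $\rho_i=1$ on all non-empty sets, constraint $i$ is a knapsack constraint with budget $k$. If both hold, it is the cardinality constraint $\bix(E)\le k$.

The \emph{size} of a unit is $s(u)=\max_i w_i(u)\le 1$. Every set of size at most $1$ is feasible, and every feasible set has size at most $R$. We denote an optimal feasible set by $O$ and its value by $\OPT$.

\subsection{The Random-Order Model}
The algorithm knows $N$, $k$, and $R$. The units arrive in uniformly random order. On arrival, a unit reveals its type and weights, and it must be accepted or rejected irrevocably. The algorithm may evaluate $f$ and the $\rho_i$ on sets of units that have arrived. It is \emph{$\alpha$-competitive} if the accepted set $S$ is always feasible and $\E[f(S)]\ge\alpha\,\OPT$ on every instance.

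Running time is measured in terms of $N$ and $d$. Oracle calls, random draws, and elementary operations on real numbers have unit cost.

\section{Polymatroid and Knapsack Constraints}\label{sec:alg}

In this section, $f$ is DR-submodular, and we work with the associated set function on $U$. Monotonicity is used only in Theorem~\ref{thm:main}. Set
\[
\epsilon=5\sqrt{\frac{\ln R}{k}},\qquad v=(1+\epsilon)k,\qquad \tau=1-4\epsilon .
\]
We may assume that $\epsilon\le1/8$ and $k\ge2c_0$, because otherwise our guarantees are met by accepting nothing. In particular, $k\ge1600$ and $\epsilon\ge5/\sqrt k$.

The algorithm draws $N$ independent uniform numbers from $[0,1]$ and assigns them to the arrivals in increasing order. The units whose numbers are below $\epsilon$ form the \emph{sample} $Q$. Every other unit $u$ receives a \emph{time} $t(u)$, obtained by mapping $[\epsilon,1]$ linearly onto $[0,1]$. Thus each unit belongs to $Q$ independently with probability $\epsilon$. Given $Q$, the times of the other units are independent and uniform in $[0,1]$.

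\subsection{Estimating the Scale}
All units of $Q$ are rejected. They are used only to compute two numbers. The first is $Z_0=\max_{u\in Q}f(\{u\})$, with $Z_0=0$ if $Q$ is empty. The second is $Z$, the larger of $Z_0$ and the value returned by Lemma~\ref{lem:offline} for the problem
\[
\max\{f(T):T\subseteq Q,\ s(T)\le1\}.
\]
Note that $Z\le\OPT$. If all sizes equal $1$, then $Z=Z_0$ and no offline computation is needed.

A unit $u$ is \emph{heavy} if $f(\{u\})>Z_0$, and \emph{light} otherwise. We call $Q$ \emph{good} if
\begin{itemize}
\item[(G1)] at most $\epsilon k$ units are heavy, and
\item[(G2)] every set $T$ of light units with $s(T)\le1$ satisfies $f(T)\le k^2Z$.
\end{itemize}

\begin{lemma}\label{lem:good}
The sample is good with probability at least $1-\epsilon$.
\end{lemma}
\begin{proof}
Let $h=\lfloor\epsilon k\rfloor$. If $N\le h$, then (G1) is immediate and (G2) follows from subadditivity. Otherwise, let $H$ consist of $h$ units with the largest singleton values, and put $Z_1=\max_{u\notin H}f(\{u\})$. The sample misses $H$ with probability at most $e^{-\epsilon h}\le1/k$. If it meets $H$, then $Z_0\ge Z_1$. In that case every heavy unit lies in $H$, and (G1) holds.

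Let $T^*$ maximize $f$ over the subsets of $U\setminus H$ of size at most $1$, and let $V=f(T^*)$. Take $\pi$ as in~\eqref{eq:additive} for $T^*$. By optimality and submodularity,
\[
0\le f(u\mid T^*\setminus\{u\})\le\pi(u)\le Z_1\qquad(u\in T^*).
\]
Suppose that $V>kZ_1/\epsilon$. The variable $\pi(T^*\cap Q)$ has mean $\epsilon V$ and variance at most $\epsilon Z_1V$. By Chebyshev's inequality, it is at least $\epsilon V/2$ except with probability $4Z_1/(\epsilon V)\le4/k$. When it is, \eqref{eq:additive} and Lemma~\ref{lem:offline} give $c_0Z\ge\epsilon V/2$.

Hence, whether or not $V>kZ_1/\epsilon$, with probability at least $1-5/k\ge1-\epsilon$ we have both (G1) and $V\le kZ/\epsilon$. For a set $T$ as in (G2), subadditivity then gives
\[
f(T)\le f(T\setminus H)+f(T\cap H)\le kZ/\epsilon+hZ_0\le k^2Z .
\]
\qed
\end{proof}

\subsection{Prices}
For $L\subseteq U$ and $\ell\ge0$, define the \emph{excess} of $L$ at level $\ell$ in constraint $i$ by
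\begin{equation}\label{eq:excess}
\ex_i(L,\ell)=\max_{T\subseteq U}\bigl(w_i(L\cap T)-\ell\rho_i(T)\bigr).
\end{equation}
Since $\rho_i$ is monotone, the maximum is attained by a subset of $L$. It can therefore be computed from the units of $L$ by submodular function minimization.

The excess is non-negative and non-decreasing in $L$. As a function of $\ell$, it is non-increasing and piecewise linear, and it vanishes for $\ell\ge|L|$. The maximizers in~\eqref{eq:excess} are closed under union, so there is a largest one, which we denote by $T_i(L,\ell)$. Wherever the derivative exists,
\begin{equation}\label{eq:slope}
\frac{\partial}{\partial\ell}\ex_i(L,\ell)=-\rho_i(T_i(L,\ell)).
\end{equation}

\begin{lemma}\label{lem:excess}
Let $\ell\ge1$ and $u\notin L$. If $u\notin T_i(L,\ell-1)$, then $\ex_i(L+u,\ell)=\ex_i(L,\ell)$.
\end{lemma}
\begin{proof}
We omit the index $i$ and put $T^*=T(L,\ell-1)$. It suffices to bound the value of an arbitrary set $T\ni u$ in the maximum defining $\ex(L+u,\ell)$.

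Let $\Delta=\rho(T\cup T^*)-\rho(T^*)$. The set $T\cup T^*$ is strictly larger than $T^*$, so it is not a maximizer at level $\ell-1$. Hence
\[
w\bigl(L\cap(T\setminus T^*)\bigr)<(\ell-1)\Delta .
\]
In particular $\Delta>0$, and so $\Delta\ge1$ by integrality. Submodularity gives $\rho(T)\ge\rho(T\cap T^*)+\Delta$. Using $w(u)\le1$, we obtain
\begin{align*}
w((L+u)\cap T)-\ell\rho(T)
&<w(L\cap T\cap T^*)-\ell\rho(T\cap T^*)+(\ell-1)\Delta+1-\ell\Delta\\
&\le\ex(L,\ell).
\end{align*}
\qed
\end{proof}

Let $z=\epsilon Z/R$, and let $S^\circ$ denote the set of light units in $S$. The \emph{potential} of $S$ at time $t$ is
\[
\Psi_t(S)=z\sum_{i=1}^d\sum_{j\ge0}(1+\epsilon)^j\,\ex_i(S^\circ,\,vt+j).
\]
Only the terms with $j<N$ can be non-zero. The \emph{price} and the \emph{surplus} of a unit $u\notin S$ are
\[
p_t(u,S)=\Psi_t(S+u)-\Psi_t(S),\qquad g_t(u,S)=e^tf(u\mid S)-p_t(u,S).
\]
Prices are non-negative, and heavy units have price zero.

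The next lemma says that the decay of the potential pays for any feasible set.

\begin{lemma}\label{lem:price}
Fix $S\subseteq U$ and a feasible set $A$. For all but finitely many $t\in[0,1]$,
\[
\sum_{u\in A\setminus S}p_t(u,S)\le\epsilon Z-\frac{\partial}{\partial t}\Psi_t(S).
\]
\end{lemma}
\begin{proof}
Write $T_{i,j}=T_i(S^\circ,vt+j)$. Adding one unit $u$ increases any excess in constraint $i$ by at most $w_i(u)$. So the terms with $j=0$ contribute at most
\[
z\sum_iw_i(A)\le zR=\epsilon Z
\]
to the left-hand side.

For $j\ge1$, Lemma~\ref{lem:excess} shows that only units of $T_{i,j-1}$ can increase the $(i,j)$-th excess. Since $A$ is feasible, the sum of these increases is at most $w_i(A\cap T_{i,j-1})\le k\rho_i(T_{i,j-1})$. The terms with $j\ge1$ therefore contribute at most
\[
z\sum_i\sum_{j\ge1}(1+\epsilon)^jk\rho_i(T_{i,j-1})
=vz\sum_i\sum_{j\ge0}(1+\epsilon)^j\rho_i(T_{i,j}).
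\]
By~\eqref{eq:slope}, the right-hand side equals $-\partial\Psi_t(S)/\partial t$.
\qed
\end{proof}

\subsection{The Algorithm and Its Feasibility}
The procedure is given in Algorithm~\ref{alg:main}. We write $S_t$ for the set of units accepted strictly before time $t$. The \emph{basic version} omits Lines~\ref{line:draw} and~\ref{line:replay}. The \emph{replay version} includes them, and it is needed only for non-monotone functions. The two versions are analyzed together until Section~\ref{subsec:monotone}.

\begin{algorithm}[t]
\caption{Polymatroid and Knapsack Constraints/Random Order}\label{alg:main}
\begin{algorithmic}[1]
\REQUIRE $N$, $k$, $R$, and a stream of units.
\ENSURE A feasible set $S$.
\STATE Assign numbers to the arrivals, reject the sample $Q$, and compute $Z_0$ and $Z$.
\STATE $S\leftarrow\emptyset$.
\FOR{each arriving unit $u\notin Q$ with $t(u)<\tau$}
  \STATE \textbf{if} $g_{t(u)}(u,S)\le0$ \textbf{then} reject $u$ and \textbf{continue}.
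  \STATE (Replay version.) Draw a Poisson process $\Pi_u$ of rate one on $[0,t(u))$.\label{line:draw}
  \STATE (Replay version.) \textbf{if} $g_\sigma(u,S_\sigma)>0$ for some $\sigma\in\Pi_u$ \textbf{then} reject $u$ and \textbf{continue}.\label{line:replay}
  \STATE \textbf{if} $S+u$ is infeasible \textbf{then} reject $u$ and \textbf{continue}.\label{line:guard}
  \STATE Accept $u$ and set $S\leftarrow S+u$.
\ENDFOR
\STATE Reject all remaining units.
\RETURN $S$.
\end{algorithmic}
\end{algorithm}

A set is feasible exactly when all its excesses at level $k$ vanish, so Line~\ref{line:guard} takes polynomial time. This line guarantees that the output is feasible. We show that it is needed only when the sample is bad.

\begin{lemma}\label{lem:feasible}
If $Q$ is good, then Line~\ref{line:guard} never rejects a unit.
\end{lemma}
\begin{proof}
We run the algorithm without Line~\ref{line:guard} and show that $S$ remains feasible.

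First, at every time $t$,
\begin{equation}\label{eq:paid}
\Psi_t(S)\le e\,f(S^\circ).
\end{equation}
Indeed, both sides start at zero, and the passage of time cannot increase the left-hand side. Accepting a heavy unit changes neither side. Accepting a light unit $u$ increases the left-hand side by
\[
p_t(u,S)<e^tf(u\mid S)\le e\,f(u\mid S^\circ).
\]

Let $J=\lceil(10\ln R)/\epsilon\rceil$ and $\lambda=v\tau+J+1$. Then $(1+\epsilon)^J\ge R^5$. Moreover, $J+1\le0.4\epsilon k+2\le\epsilon k$ and $v\tau\le(1-3\epsilon)k$, so $\lambda\le(1-2\epsilon)k$.

We claim that $\ex_i(S^\circ,\lambda)=0$ always holds for every $i$. Suppose that this first fails when a light unit is accepted at time $t<\tau$, and let $S$ include that unit. The unit has positive singleton value, so $Z>0$.

Before this acceptance $S^\circ$ was feasible, and hence now $s(S^\circ)\le R+1$. First-fit packing splits $S^\circ$ into at most $2(R+1)+1\le4R$ sets of size at most $1$. By (G2) and subadditivity,
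\[
f(S^\circ)\le4Rk^2Z\le4R^3Z .
\]
On the other hand, a set with positive value in~\eqref{eq:excess} at level $\lambda$ has rank at least $1$. Since $vt+J\le\lambda-1$, we get $\ex_i(S^\circ,vt+J)>1$ for some $i$. Thus
\[
\Psi_t(S)>z(1+\epsilon)^J\ge\epsilon R^4Z>4eR^3Z,
\]
where we used $\epsilon R\ge\epsilon k\ge5\sqrt k>4e$. This contradicts~\eqref{eq:paid} and proves the claim.

Finally, let $T\subseteq S$ be non-empty. By the claim and (G1),
\[
w_i(T)\le\lambda\rho_i(T)+\epsilon k\le k\rho_i(T).
\]
\qed
\end{proof}

\subsection{The Expected Surplus}
In this subsection we fix a good sample $Q$, and all expectations are conditional on it. By Lemma~\ref{lem:feasible}, we may ignore Line~\ref{line:guard}. For $u\notin Q$, let $G(u)=g_{t(u)}(u,S_{t(u)})$ if $u$ is accepted, and $G(u)=0$ otherwise. Thus $G(u)\ge0$.

\begin{lemma}\label{lem:leave-one-out}
In both versions, every unit $u\notin Q$ satisfies
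\[
\E[G(u)]\ge\int_0^\tau\E\bigl[\mathbf 1[u\notin S_t]\,g_t(u,S_t)\bigr]\,dt,
\]
where the quantity inside the expectation is zero if $u\in S_t$. In the replay version, we also have $\Pr[u\in S_t]\le1-e^{-t}$ for all $t\le\tau$.
\end{lemma}
\begin{proof}
Fix the times and the Poisson processes of all units other than $u$. Let $S'_t$ be the set accepted before time $t$ in the run from which $u$ is omitted. This set is now determined, and it does not depend on $t(u)$ or $\Pi_u$.

The decision on a unit depends only on the sample, on the unit's own time and Poisson process, and on the history of acceptances. A rejection therefore has no effect on later decisions, and we have
\begin{equation}\label{eq:coupling}
u\notin S_t\quad\Longrightarrow\quad S_\sigma=S'_\sigma\ \text{ for all }\sigma\le t .
\end{equation}
Let $W=\{t\in[0,\tau):g_t(u,S'_t)>0\}$, and let $m(t)$ be the Lebesgue measure of $W\cap[0,t)$.

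By~\eqref{eq:coupling}, if $u$ arrives at time $t$, it is accepted with probability $\mathbf 1[t\in W]\,q(t)$, and its surplus is $g_t(u,S'_t)$. Here $q(t)=1$ in the basic version. In the replay version $q(t)=e^{-m(t)}$, which is the probability that $\Pi_u$ misses $W$.

In both versions, $q(t)\ge\Pr[u\notin S_t]$. This is trivial in the basic version. In the replay version, $t(u)$ is uniform and $m'=\mathbf 1_W$ almost everywhere, so
\[
\Pr[u\in S_t]=\int_0^t\mathbf 1[\sigma\in W]\,e^{-m(\sigma)}\,d\sigma=1-e^{-m(t)} .
\]
This also proves the second assertion, because $m(t)\le t$.

Consequently,
\begin{align*}
\E[G(u)]&=\int_0^\tau q(t)\max\{g_t(u,S'_t),0\}\,dt\\
&\ge\int_0^\tau\Pr[u\notin S_t]\,g_t(u,S'_t)\,dt\\
&=\int_0^\tau\E\bigl[\mathbf 1[u\notin S_t]\,g_t(u,S_t)\bigr]\,dt,
\end{align*}
where the last equality is~\eqref{eq:coupling}. Averaging over the randomness of the other units completes the proof.
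\qed
\end{proof}

\begin{lemma}\label{lem:key}
Let $O'=O\setminus Q$. In both versions,
\[
e^\tau\E[f(S_\tau)]\ge\int_0^\tau e^t\,\E[f(S_t\cup O')]\,dt-\epsilon\,\OPT .
\]
\end{lemma}
\begin{proof}
Consider $e^tf(S_t)-\Psi_t(S_t)$ as a function of $t$. It starts at zero and jumps by $G(u)$ when $u$ is accepted. Between acceptances, its derivative is $e^tf(S_t)+D_t$, where $D_t$ is the value of $-\partial\Psi_t(S)/\partial t$ at $S=S_t$. Since $\Psi_\tau\ge0$ and $G\ge0$,
\begin{equation}\label{eq:path}
e^\tau f(S_\tau)\ge\sum_{u\in O'}G(u)+\int_0^\tau\bigl(e^tf(S_t)+D_t\bigr)\,dt .
\end{equation}
By submodularity and Lemma~\ref{lem:price}, for almost every $t$,
\[
\sum_{u\in O'\setminus S_t}g_t(u,S_t)\ge e^t\bigl(f(S_t\cup O')-f(S_t)\bigr)-\epsilon Z-D_t .
\]
Take expectations in~\eqref{eq:path}, apply Lemma~\ref{lem:leave-one-out} to each $u\in O'$, and substitute the last inequality. The terms $e^tf(S_t)$ and $D_t$ cancel. The lemma follows from $\tau Z\le\OPT$.
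\qed
\end{proof}

\subsection{Maximization of Monotone Functions}\label{subsec:monotone}
It remains to average over the sample. By~\eqref{eq:additive}, $\E[f(O\setminus Q)]\ge(1-\epsilon)\OPT$. The set $O\setminus Q$ is feasible, so its value never exceeds $\OPT$. Lemma~\ref{lem:good} therefore gives
\begin{equation}\label{eq:sample-loss}
\E\bigl[\mathbf 1[Q\text{ is good}]\,f(O\setminus Q)\bigr]\ge(1-2\epsilon)\OPT .
\end{equation}

\begin{theorem}\label{thm:main}
Let $f$ be non-negative, monotone, and DR-submodular. Under the constraints~\eqref{eq:feasible}, the basic version of Algorithm~\ref{alg:main} runs in polynomial time and has competitive ratio
\[
1-\frac1e-O\Bigl(\sqrt{\frac{\log R}{k}}\Bigr).
\]
\end{theorem}
\begin{proof}
Fix a good sample. Monotonicity gives $f(S_t\cup O')\ge f(O')$, so Lemma~\ref{lem:key} implies
\[
\E[f(S_\tau)\mid Q]\ge(1-e^{-\tau})f(O\setminus Q)-\epsilon\,\OPT .
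\]
For a bad sample, the output has non-negative value. By~\eqref{eq:sample-loss} and the bound $e^{-\tau}\le1/e+4\epsilon$, the expected value of the output is at least
\[
\bigl((1-e^{-\tau})(1-2\epsilon)-\epsilon\bigr)\OPT\ge(1-1/e-7\epsilon)\OPT .
\]
Each arrival requires $O(dN)$ submodular function minimizations, and Lemma~\ref{lem:offline} is invoked once.
\qed
\end{proof}

The bounds of Section~\ref{sec:intro} follow by taking $R=k=r$ for a cardinality constraint, $R=r$ for a polymatroid, and $R=dk$ for $d$ knapsacks. In the first two cases $Z=Z_0$, so only $f(\{u\})$ and $f(S+u)$ are queried when $u$ arrives, and rejected units need not be stored. For a cardinality constraint the excess is simply $\max\{|L|-\ell,0\}$.

\subsection{Maximization of Non-monotone Functions}
The replay test plays the role of the damping in measured continuous greedy~\cite{FNSmcg}. It limits the probability with which each unit is accepted.

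\begin{theorem}\label{thm:nonmono}
Let $f$ be non-negative and DR-submodular. Under the constraints~\eqref{eq:feasible}, the replay version of Algorithm~\ref{alg:main} runs in expected polynomial time and has competitive ratio $1/e-O(\sqrt{(\log R)/k})$.
\end{theorem}
\begin{proof}
Fix a good sample. By Lemma~\ref{lem:leave-one-out}, each unit lies in $S_t$ with probability at most $1-e^{-t}$. Applying Lemma~\ref{lem:sampling} to $T\mapsto f(T\cup O')$ gives $\E[f(S_t\cup O')]\ge e^{-t}f(O')$. Lemma~\ref{lem:key} then implies
\[
\E[f(S_\tau)\mid Q]\ge\tau e^{-\tau}f(O\setminus Q)-\epsilon\,\OPT .
\]
Since $\tau e^{-\tau}\ge(1-4\epsilon)/e$, inequality~\eqref{eq:sample-loss} yields the ratio $1/e-7\epsilon$. Each process $\Pi_u$ has at most one point in expectation, which gives the bound on the running time.
\qed
\end{proof}

\section{Hardness for a Cardinality Constraint}\label{sec:hard}

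We now consider the constraint $\bix(E)\le r$ with $r\ge2$. It is a special case of both polymatroid and knapsack constraints. The ground set will be $E=E'\cup\{\bot\}$, where the dummy type $\bot$ has no effect on $f$. The algorithm may know $f$ in advance and may use unlimited computation.

\subsection{A Hard Supply}

\begin{lemma}\label{lem:supply}
For every $r\ge2$ and $\delta>0$, there are a set $E'$ and an integer $N$ with the following property. For every online algorithm that accepts at most $r$ units, there is a supply $\bic$ with $\bic(E)=N$ such that
\begin{itemize}
\item[(1)] $\bic(a)=r$ for some $a\in E'$, and
\item[(2)] with probability at least $1-\delta$, the algorithm accepts at most one unit of each type in $E'$.
\end{itemize}
\end{lemma}
\begin{proof}
We may assume that $\delta\le1$. Let $\gamma=\delta/(r2^{r+3})$. Choose the values $\bic(a)$, $a\in E'$, independently from $\{0,\dots,r\}$, with $\Pr[\bic(a)=j]$ proportional to $\gamma^j$. Take $E'$ large enough that (1) holds with probability at least $1/2$. Call it a \emph{repetition} if two accepted units have the same type in $E'$.

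We first consider a continuous-time model without dummies. The units arrive at independent uniform times in $[0,1]$, and the algorithm sees the times but not the total number of units. Suppose that the $j$-th unit of type $a$ arrives at time $t$. The density of the history up to this arrival factorizes over the types. Given this history, the probability that $\bic(a)=j+b$, for $0\le b\le r-j$, is therefore proportional to
\[
\gamma^{j+b}\,\frac{(j+b)!}{b!}\,(1-t)^b .
\]
The ratio of this weight to the weight for $b=0$ is
\[
\gamma^b\binom{j+b}{b}(1-t)^b\le2^r\gamma^b .
\]
Summing over $b\ge1$, the conditional probability that another unit of type $a$ is still to come is at most $2^{r+1}\gamma$.

Whether the current unit is accepted depends only on the history and on the algorithm's own coins. The bound therefore applies at each of the at most $r$ acceptances. A repetition requires accepting a unit that is not the last of its type. So, for any algorithm in this model, a repetition has probability at most $r2^{r+1}\gamma=\delta/4$.

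Now take an integer $N\ge4(r|E'|)^2/\delta$, and pad each supply with dummies to $N$ units. Let $\mathcal A$ be an algorithm for streams of length $N$. We simulate $\mathcal A$ in the continuous-time model. A unit arriving at time $t$ is placed in position $\lceil Nt\rceil$, and the skipped positions are filled with dummies. The simulation stops if two units claim the same position.

For every supply, such a collision has probability at most $\delta/4$. Conditional on no collision, $\mathcal A$ sees a uniformly random order of the padded supply. Hence the probability that $\mathcal A$ makes a repetition, averaged over the supply, is at most $\delta/4+\delta/4$. Conditioning on (1) at most doubles this average. So some supply satisfies both (1) and (2).
\qed
\end{proof}

\subsection{Monotone DR-Submodular Functions}

\begin{theorem}\label{thm:hard}
For every $r\ge2$, no online algorithm for maximizing a monotone DR-submodular function subject to $\bix(E)\le r$ has competitive ratio greater than $1-(1-1/r)^r$. The same holds for monotone submodular set functions.
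\end{theorem}
\begin{proof}
Fix $\delta>0$, take $E'$ and $N$ from Lemma~\ref{lem:supply}, and let
\[
f(\bix)=1-\prod_{a\in E'}\max\Bigl\{0,\ 1-\frac{\bix(a)}r\Bigr\}.
\]
If $\bix(a)<r$, the marginal value of type $a$ is $1/r$ times the product over the other types. Otherwise it is zero. This quantity is non-negative and non-increasing in $\bix$, so $f$ is monotone and DR-submodular.

For the supply given by the lemma, $\OPT=1$ by (1). A solution with at most $r$ units and no repetition has value at most $1-(1-1/r)^r$, and every solution has value at most $1$. By (2), the expected value of the algorithm is at most $1-(1-1/r)^r+\delta$. Since $\delta$ is arbitrary, the first claim follows.

For set functions, regard the units as distinct elements with uniformly random names. Value queries on the elements that have arrived reveal nothing beyond their types, so the same bound applies.
\qed
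\end{proof}

Combining Theorems~\ref{thm:main} and~\ref{thm:hard} gives the limit announced in Section~\ref{sec:intro}.

\begin{corollary}
As $r\to\infty$, the optimal competitive ratio of the monotone submodular secretary problem with cardinality bound $r$ tends to $1-1/e$. The limit is the same for polynomial-time algorithms and for unrestricted ones.
\end{corollary}

\subsection{Monotone Lattice Submodular Functions}

\begin{theorem}\label{thm:lattice}
For every $r\ge2$, no online algorithm for maximizing a monotone lattice submodular function subject to $\bix(E)\le r$ has a positive competitive ratio.
\end{theorem}
\begin{proof}
Fix $\delta>0$ and take $E'$ and $N$ from Lemma~\ref{lem:supply}. Let $f(\bix)=1$ if $\bix(a)\ge2$ for some $a\in E'$, and $f(\bix)=0$ otherwise. This function is monotone. It is lattice submodular because
\[
f(\bix\vee\biy)=\max\{f(\bix),f(\biy)\},\qquad f(\bix\wedge\biy)\le\min\{f(\bix),f(\biy)\}.
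\]
For the supply given by the lemma, $\OPT=1$, while the expected value of the algorithm is at most $\delta$.
\qed
\end{proof}

\begin{thebibliography}{99}
\bibitem{AD} Agrawal, S., Devanur, N.R.: Fast algorithms for online stochastic convex programming. In: SODA (2015)
\bibitem{ASS} Agrawal, S., Shadravan, M., Stein, C.: Submodular secretary problem with shortlists. In: ITCS (2019)
\bibitem{AAP} Awerbuch, B., Azar, Y., Plotkin, S.: Throughput-competitive on-line routing. In: FOCS (1993)
\bibitem{BV} Badanidiyuru, A., Vondr\'ak, J.: Fast algorithms for maximizing submodular functions. In: SODA (2014)
\bibitem{BHZ} Bateni, M., Hajiaghayi, M., Zadimoghaddam, M.: Submodular secretary problem and extensions. ACM Trans. Algorithms 9(4) (2013)
\bibitem{BFLS} Buchbinder, N., Feldman, M., Liu, S., Sarkar, S.: Semi-streaming algorithms for submodular maximization under random arrival order. arXiv:2605.14296 (2026)
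\bibitem{BFNS14} Buchbinder, N., Feldman, M., Naor, J., Schwartz, R.: Submodular maximization with cardinality constraints. In: SODA (2014)
\bibitem{BFNS15} Buchbinder, N., Feldman, M., Naor, J., Schwartz, R.: A tight linear time $(1/2)$-approximation for unconstrained submodular maximization. SIAM J. Comput. 44(5) (2015)
\bibitem{CCPV} Calinescu, G., Chekuri, C., P\'al, M., Vondr\'ak, J.: Maximizing a monotone submodular function subject to a matroid constraint. SIAM J. Comput. 40(6) (2011)
\bibitem{EN} Ene, A., Nguyen, H.L.: A reduction for optimizing lattice submodular functions with diminishing returns. arXiv:1606.08362 (2016)
\bibitem{Feldman} Feldman, M.: Guess free maximization of submodular and linear sums. Algorithmica 83 (2021)
\bibitem{FNSsec} Feldman, M., Naor, J., Schwartz, R.: Improved competitive ratios for submodular secretary problems. In: APPROX (2011)
\bibitem{FNSmcg} Feldman, M., Naor, J., Schwartz, R.: A unified continuous greedy algorithm for submodular maximization. In: FOCS (2011)
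\bibitem{FZ} Feldman, M., Zenklusen, R.: The submodular secretary problem goes linear. SIAM J. Comput. 47(2) (2018)
\bibitem{Fujishige} Fujishige, S.: Submodular Functions and Optimization, 2nd edn. Elsevier (2005)
\bibitem{GHKQ} Gujjar, R., Hua, K., Kleinberg, R., Qiu, F.V.: The $k$-fold matroid secretary problem. Preprint (2025)
\bibitem{GRST} Gupta, A., Roth, A., Schoenebeck, G., Talwar, K.: Constrained non-monotone submodular maximization: offline and secretary algorithms. In: WINE (2010)
\bibitem{HJPSZ} Hathcock, D., Jin, B., Patton, K., Sarkar, S., Zlatin, M.: The online submodular assignment problem. In: FOCS (2024)
\bibitem{KPV} Kapralov, M., Post, I., Vondr\'ak, J.: Online submodular welfare maximization: greedy is optimal. In: SODA (2013)
\bibitem{KRTV} Kesselheim, T., Radke, K., T\"onnis, A., V\"ocking, B.: Primal beats dual on online packing LPs in the random-order model. SIAM J. Comput. 47(5) (2018)
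\bibitem{KT} Kesselheim, T., T\"onnis, A.: Submodular secretary problems: cardinality, matching, and linear constraints. In: APPROX (2017)
\bibitem{Kleinberg} Kleinberg, R.: A multiple-choice secretary algorithm with applications to online auctions. In: SODA (2005)
\bibitem{KMZ} Korula, N., Mirrokni, V., Zadimoghaddam, M.: Online submodular welfare maximization: greedy beats $1/2$ in random order. SIAM J. Comput. 47(3) (2018)
\bibitem{LRVZ} Liu, P., Rubinstein, A., Vondr\'ak, J., Zhao, J.: Cardinality constrained submodular maximization for random streams. In: NeurIPS (2021)
\bibitem{MSV} Mirrokni, V., Schapira, M., Vondr\'ak, J.: Tight information-theoretic lower bounds for welfare maximization in combinatorial auctions. In: EC (2008)
\bibitem{NW} Nemhauser, G.L., Wolsey, L.A.: Best algorithms for approximating the maximum of a submodular set function. Math. Oper. Res. 3(3) (1978)
\bibitem{NF} Norouzi-Fard, A., Tarnawski, J., Mitrovi\'c, S., Zandieh, A., Mousavifar, A., Svensson, O.: Beyond $1/2$-approximation for submodular maximization on massive data streams. In: ICML (2018)
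\bibitem{SY} Soma, T., Yoshida, Y.: Maximizing monotone submodular functions over the integer lattice. Math. Program. 172 (2018). arXiv:1503.01218
\bibitem{Sviridenko} Sviridenko, M.: A note on maximizing a submodular set function subject to a knapsack constraint. Oper. Res. Lett. 32(1) (2004)
\bibitem{Terao} Terao, T.: Nearly-linear query algorithm for submodular maximization subject to a matroid constraint. arXiv:2611.05021 (2026)
\end{thebibliography}

\end{document}
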